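# When Is Robust Inference on Average Treatment Effects Possible? Necessary and Sufficient Conditions for Arbitrary Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper characterizes the pairs of outcome and propensity score models under which average treatment effects can be estimated uniformly over all covariate distributions. Under selection on observables, this is possible if and only if the two models do not shatter arbitrarily large sets of *common* points at any fixed scale. Neither function need be estimable. When the largest such set has about $V$ points at all scales, the minimax rate is $n^{-1/2}+V/n$ up to logarithms. For general models we give upper and lower bounds, and show that neither can be improved in terms of the dimension, apart from logarithms. The characterization rests on a converse to double robustness: every estimable model is approximately a small union of models in which, for each unit, either the regression or the propensity score is known. A single estimator attains the upper bound, adapts across any list of models, and yields uniformly valid Wald intervals.

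## 1 Introduction

Selection on observables identifies average treatment effects without functional form assumptions. Inference is different: if the outcome regression and the propensity score are both unrestricted, no estimator is uniformly consistent (Robins and Ritov, 1997). Every empirical study therefore restricts at least one of the two functions, and it matters which restrictions are enough.

Farrell (2015) and Belloni, Chernozhukov and Hansen (2014) showed that sparsity of both functions is enough, under eigenvalue conditions on the covariates. Later work has produced many other sufficient conditions, and minimax results for particular classes. We study the general question. Given *any* class of regressions and *any* class of propensity scores, is uniformly valid inference possible, and at what rate?

We establish four main results.

1. The answer is governed by the number of covariate values at which both classes are free to vary, their *mutual dimension*. Uniform consistency is possible exactly when this number is finite at every scale. For finite-dimensional models, which may grow with $n$, the dimension gives the minimax rate up to logarithms.
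2. Double robustness, applied unit by unit, is the only reason a treatment effect can be uniformly estimable in such a model.
3. One estimator attains our upper bounds simultaneously over a countable list of models. It gives valid Wald intervals when either of two nonparametric models is correct and the other is arbitrarily wrong.
4. The same estimator combines $M$ first-stage estimators, such as lasso fits over a grid of penalties, at the optimal cost $\log(M)/n$. This addresses the penalty choice problem with which Farrell (2015) concludes.

The main idea is to stop trying to estimate the two functions. We use the doubly-robust score of Robins, Rotnitzky and Zhao (1994), but choose its arguments sequentially so that the residuals are orthogonal to a family of test functions. A combinatorial argument shows that a small family suffices.

Several lines of work are close to ours. Chernozhukov et al. (2018) require the product of the two estimation errors to be small, which is optimal when nothing else is known (Balakrishnan, Kennedy and Wasserman, 2023). In sparse models, one very sparse function can suffice: see Athey, Imbens and Wager (2018), Bradic, Wager and Zhu (2019), Bradic, Chernozhukov, Newey and Zhu (2019), Wang and Shah (2024), and Liu, Wang and Wang (2023), who allow either function to be the sparse one. Hirshberg and Wager (2021) treat convex Donsker regression classes, and Robins et al. (2008, 2009) treat Hölder classes. Benkeser et al. (2017) and van der Laan, Luedtke and Carone (2024) obtain doubly-robust inference under further conditions on the first-stage fits. Cui and Tchetgen Tchetgen (2024) study first-stage selection.

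The most general rates we know are due to Gu, Yin, Cai and Fan (2026), Gu (2026), and Hu and Simchi-Levi (2026). They are stated in terms of the separate approximation and estimation errors of black-box learners, and include the second-order rate when only one function is learnable. Their lower bounds concern a least favorable class with given error budgets. Our lower bound holds for every individual pair of classes, and our upper bound can be nearly parametric when neither class is learnable. Our estimator also needs no knowledge of which function is simpler.

The mutual dimension was introduced in learning theory by Hu and Peale (2023). Their multiaccuracy theorem, combined with the argument of Kim et al. (2022), would give the sufficiency half of our consistency criterion. That route controls a first-order error, of order $\sqrt{V/n}$ at best, whereas inference in growing models needs the second-order term $V/n$. We also build on a halving argument of Alon, Hanneke, Holzman and Moran (2021), on defensive forecasting (Vovk, Takemura and Shafer, 2005), and on moment matching as used by Wu and Yang (2016) and, for discrete covariates, by Zeng et al. (2024).

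Section 2 gives an overview. Section 3 states the assumptions and Section 4 gives examples. Section 5 presents the estimator and the inference results, Section 6 the lower bounds, and Section 7 concludes. Proofs are in the appendices.

## 2 Overview of Results and Notation

### 2.1 Treatment Effects and the Mutual Dimension

Let $D\in\{0,\dots,\mathcal T\}$ be a treatment, $Y(t)$ the potential outcomes, $Y=Y(D)$, and $X$ a covariate in an arbitrary measurable space $\mathcal X$. Fix a level $t$ and write
$$\mu_t=\mathbb E[Y(t)],\qquad \mu_t(x)=\mathbb E[Y\mid D=t,X=x],\qquad p_t(x)=\mathbb P[D=t\mid X=x].$$

A *model* $\mathcal M=(\mathcal F,\mathcal G)$ is a pair of nonempty classes of measurable functions on $\mathcal X$, with values in $[0,1]$ and $[\kappa,1]$ respectively. It may depend on $n$. Let $\mathbf P(\mathcal M)$ contain all laws that satisfy the assumptions of Section 3 at level $t$ and have $\mu_t(\cdot)\in\mathcal F$ and $p_t(\cdot)\in\mathcal G$. The law of $X$ is unrestricted. The minimax risk is
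$$R_n(\mathcal M)=\inf_{\hat\mu}\sup_{P\in\mathbf P(\mathcal M)}\mathbb E_P|\hat\mu-\mu_t|.$$

A class *$\epsilon$-shatters* $x_1,\dots,x_m$ if there are numbers $r_1,\dots,r_m$ with the following property: for every $S\subset\{1,\dots,m\}$, some member $f_S$ has $f_S(x_i)\ge r_i+\epsilon$ for $i\in S$ and $f_S(x_i)\le r_i$ for $i\notin S$. The largest such $m$ is the fat-shattering dimension of the class (Alon et al., 1997).

The *mutual dimension* $V(\epsilon,\delta)$ is the supremum of the sizes of sets that are both $\epsilon$-shattered by $\mathcal F$ and $\delta$-shattered by $\mathcal G$. With suprema over $\epsilon,\delta\in(0,1]$ and $\sup\emptyset=0$, define
$$\underline r_n=\sup\ \epsilon\delta\,\frac{n\wedge V(\epsilon,\delta)}{n},\qquad \bar r_n=\sup\big\{\epsilon\delta:\ V(\epsilon,\delta)\ge n(\epsilon\vee\delta)^2\big\}.$$

**Theorem 1 (Characterization).**

1. If $\mathcal M$ does not depend on $n$, then $R_n(\mathcal M)\to0$ if and only if $V(\epsilon,\epsilon)<\infty$ for every $\epsilon>0$.
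2. There are constants $c,C>0$, depending only on $\kappa$, such that for every model and every $n\ge2$,
$$\frac{c\,\underline r_n}{\log^3n}-\frac C{\sqrt n}\ \le\ R_n(\mathcal M)\ \le\ C\Big(\frac1{\sqrt n}+\bar r_n\log^2n\Big).$$

The parametric term is unavoidable once $\mathcal F$ contains a nonconstant function, because the law of $X$ is unknown. The next result follows directly from the definitions of $\underline r_n$ and $\bar r_n$.

**Corollary 1 (Finite-Dimensional Models).** If $V(1/2,1/2)\ge V_0$ and $V(\epsilon,\delta)\le V_1$ at all scales, then
$$\frac{c\,(n\wedge V_0)}{n\log^3n}-\frac C{\sqrt n}\le R_n(\mathcal M)\le C\Big(\frac1{\sqrt n}+\frac{V_1\log^2n}{n}\Big).$$

When $V_0$ and $V_1$ are comparable, root-$n$ estimation is therefore possible if and only if the mutual dimension is at most of order $\sqrt n$, up to logarithms. For other models $\underline r_n$ and $\bar r_n$ can differ. Section 6 shows that both extremes occur.

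### 2.2 A Converse to Double Robustness

Fix $x_1,\dots,x_n$. A *chart* is a pair $(A,v)$, where $A\subset\{1,\dots,n\}$ and $v\in[0,1]^n$ is a rational vector with $v_i\ge\kappa$ for $i\notin A$. The chart *fits* $(f,g)$ at scale $(\epsilon,\delta)$ if
$$|f(x_i)-v_i|\le\epsilon\ \text{ for } i\in A,\qquad |g(x_i)-v_i|\le\delta\ \text{ for } i\notin A.$$
Thus a chart supplies the regression for some units and the propensity score for the rest. A researcher who knew a fitting chart could impute on $A$ and weight by inverse probabilities off $A$.

An *$(\epsilon,\delta)$-cover* is a family of charts containing a fit for every $(f,g)\in\mathcal F\times\mathcal G$. Let $H_n(\epsilon,\delta)$ be the logarithm of the size of the smallest cover, maximized over $x_1,\dots,x_n$.

**Theorem 2 (Structure of Estimable Models).** For every model, $n\ge2$ and $\epsilon,\delta\ge1/n$,
$$(\log2)\,[n\wedge V(11\epsilon,11\delta)]\ \le\ H_n(5\epsilon,5\delta)\ \le\ C\,[n\wedge V(\epsilon,\delta)]\log^2n.$$

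Theorems 1 and 2 give a dichotomy for fixed models. Either no uniformly consistent estimator exists, or at each accuracy the model is covered on any sample by $e^{O(\log^2n)}$ charts.

### 2.3 Notation

The sample is $\{(y_i,d_i,x_i)\}_{i=1}^n$. We write $d_i^t=1\{d_i=t\}$, $f_i=\mu_t(x_i)$, $g_i=p_t(x_i)$ and $[n]=\{1,\dots,n\}$. The function $\operatorname{cl}(\cdot)$ clips a number to $[-1,1]$. Constants $c$ and $C$ may change from line to line and depend only on $\kappa$ unless stated otherwise.

The symbol $\mathbb E_i$ denotes expectation given $x_1,\dots,x_n$ and $(y_j,d_j)_{j<i}$. A sequence is *predictable* if its $i$th term is a function of these variables.

## 3 Treatment Effects Model

We impose the following conditions at each treatment level of interest.

**Assumption 1 (Identification).**

- (a) $\mathbb E[Y(t)\mid D,X]=\mathbb E[Y(t)\mid X]$.
- (b) $p_t(X)\ge\kappa$ for a known $\kappa\in(0,1/4]$.

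**Assumption 2 (Data Generating Process).**

- (a) The sample is i.i.d.
- (b) $\mu_t(X)\in[0,1]$.
- (c) $\mathbb E[(Y-\mu_t(X))^4\mid D=t,X]\le1$.

Assumption 1 gives $\mu_t=\mathbb E[\mu_t(X)]$. Any known bounds on the regression and the conditional fourth moment reduce to Assumption 2 after an affine change of units. Outcomes may be unbounded and heteroskedastic. There is no moment, density or eigenvalue condition on $X$.

**Remark 1 (Measurability).** As is customary for arbitrary classes, we assume that the event "a given finite family of charts is a cover" is measurable in $(x_1,\dots,x_n)$. This is automatic for countable classes. We write $\mathcal C(\epsilon,\delta)$ for the first smallest cover of the sample in a fixed enumeration.

## 4 Models of Small Mutual Complexity

The bias of our estimator is controlled by an entropy sum along a curve on which $\epsilon\delta$ is constant. For an integer $L\ge1$ and $0\le l\le L$, set
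$$\epsilon_l=2^{-L-l},\qquad \delta_l=2^{-L+l},\qquad h_l=H_n(\epsilon_l,\delta_l)\vee H_n(\delta_l,\epsilon_l),$$
and define
$$\Gamma_n(\mathcal M)=\min_{1\le L\le\log_2n}\Big\{4^{-L}+\frac{h_0}n+\sum_{l=1}^L\epsilon_l\sqrt{\frac{h_l}n}\Big\}.\tag{1}$$

**Lemma 1.** For every model and $n\ge2$,
$$\Gamma_n\le C(\bar r_n+1/n)\log^2n\qquad\text{and}\qquad \underline r_n\le\bar r_n\le\sqrt{\underline r_n}.$$
Moreover, $\bar r_m\le(n/m)\bar r_n$ for $m\le n$.

### 4.1 Parametric and Nonparametric Examples

**Example 1 (Index models).** Let $\mathcal F=G_Y\circ\mathcal H_Y$ and $\mathcal G=G_D\circ\mathcal H_D$. The links are nondecreasing and rise by more than $1/2$ in total. The index classes are closed under positive multiples, as sparse linear functions, trees and neural networks with unrestricted output weights are.

Let $V_0$ be the size of the largest set on which both index classes realize every strict sign pattern. Let $V_1$ be the same quantity for $\mathcal H_Y-\mathcal H_Y$ and $\mathcal H_D-\mathcal H_D$. Rescaling the indices gives $V(1/2,1/2)\ge V_0$. On a shattered set, the difference of the indices for $S$ and its complement is positive on $S$ and negative off $S$, so $V(\epsilon,\delta)\le V_1$. Hence Corollary 1 applies.

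For linear spans of two arbitrary dictionaries, $V_0=V_1$. Both equal the largest number of covariate values at which each dictionary gives linearly independent vectors. This can be far below the dimension of either span.

**Example 2 (Sparsity with an arbitrary design).** Suppose $\mu_t(x)=G(x'\beta)$, where $x\in\mathbb R^p$, $\beta$ has at most $s\geq1$ nonzero entries, and $G$ is a known nondecreasing link. Leave $p_t$ unrestricted, and use charts with $A=[n]$.

For a fixed support and dyadic $\epsilon$, the vector $(\lceil G(x_i'\beta)/\epsilon\rceil)_{i\le n}$ is determined by the signs of at most $n/\epsilon$ affine functions of $\beta$. Any $N$ affine functions on $\mathbb R^s$ have at most $(2N+1)^s$ sign vectors. Thus $h_l\le Cs\log(pn)$, and
$$\Gamma_n\le Cs\log(pn)/n.$$

Now let $G$ be *unknown* and nondecreasing. The ordering of the $x_i'\beta$ is determined by at most $n^2$ signs, and each ordering admits at most $(n+1)^{1/\epsilon}$ rounded monotone sequences. Choosing $2^{-L}\asymp(\log n/n)^{1/3}$ gives
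$$\Gamma_n\le C\{s\log(pn)/n+(\log n/n)^{2/3}\}.$$

The same bounds hold with the roles of the two functions exchanged. They also hold for sparse multinomial logistic scores with overlap at all levels, by rounding each log-odds, with constants depending on $\mathcal T$. By Section 5, it therefore suffices for inference that *either* function be a monotone transformation of an index with $s\log(pn)=o(\sqrt n)$. One need not know which function, which link, or the value of $s$.

**Example 3 (Doubly-robust inference).** Fix $\mathcal F$ and $\mathcal G$, and assume only that $\mu_t(\cdot)\in\mathcal F$ *or* $p_t(\cdot)\in\mathcal G$. This is a union of two models, each with one unrestricted class.

Suppose both fat-shattering dimensions are $O(\epsilon^{-a})$ with $a<2$. In either model, $V(\epsilon,\delta)\ge n(\epsilon\vee\delta)^2$ implies
$$(\epsilon\delta)^{(2+a)/2}\le(\epsilon\wedge\delta)^a(\epsilon\vee\delta)^2=O(1/n).$$
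So $\bar r_n=O(n^{-2/(2+a)})$, and Theorem 4 gives root-$n$ intervals valid over the whole union.

Suppose instead that one of the dimensions exceeds $\epsilon^{-a}$ along a sequence $\epsilon\to0$, with $a>2$. Then $\underline r_n\ge cn^{-1/a}$ along a sequence of sample sizes, and root-$n$ estimation is impossible. The Donsker exponent $a=2$ is thus the exact threshold for doubly-robust inference, for every pair of classes.

**Example 4 (Neither function is learnable).** Let $\mathcal X=[0,1]^2$. Let $\mathcal F$ contain all functions that are nondecreasing in both coordinates. Let $\mathcal G$ contain all functions that are nondecreasing in the first and nonincreasing in the second. The first class is unrestricted on the antidiagonal and the second on the diagonal, so neither function can be estimated uniformly.

Consider a mutually shattered set. If $x_i\le x_j$ coordinatewise for $i\ne j$, a function that is high at $x_i$ and low at $x_j$ shows that $r_j\ge r_i+\epsilon$. So chains have at most $1/\epsilon$ points. The same argument for $\mathcal G$ shows that antichains have at most $1/\delta$ points. By Dilworth's theorem, $V(\epsilon,\delta)\le1/(\epsilon\delta)$. Hence $\bar r_n\le n^{-1/2}$ and
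$$R_n\le Cn^{-1/2}\log^2n.$$
If $\mathcal G$ is instead nondecreasing in both coordinates, both classes shatter the antidiagonal, and no estimator is uniformly consistent.

## 5 Main Results on Treatment Effect Estimation and Inference

### 5.1 Estimation Procedure

The researcher supplies a finite or countable list of models $\mathcal M_1,\mathcal M_2,\dots$. She also supplies $M\ge1$ predictable first-stage sequences $\tilde f_{j,i}\in[0,1]$ and $\tilde g_{j,i}\in[\kappa,1]$, $j\le M$. These may be constants, or lasso fits on the preceding observations evaluated at $x_i$.

We construct predictable forecasts $\hat z_i=(\hat f_i,\hat g_i)$ in $\mathcal Z=[0,1]\times[\kappa,1]$ and set
$$\hat\mu_t=\frac1n\sum_{i=1}^n\psi_i,\qquad \psi_i=\hat f_i+\frac{d_i^t(y_i-\hat f_i)}{\hat g_i}.\tag{2}$$
Sequential averages of this form appear in Luedtke and van der Laan (2016). What is specific to our procedure is the choice of forecasts.

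**Forecasts.** A *test* $\zeta$ is a predictable sequence of continuous functions $\zeta_i:\mathcal Z\to[-1,1]$, together with a weight $w>0$ and a type, $Y$ or $D$. Weights depend only on the covariates and sum to at most one. The residual of a test is $e_i=d_i^t(y_i-\hat f_i)$ for type $Y$ and $e_i=d_i^t-\hat g_i$ for type $D$.

Each test generates the *bets* $u=\pm2^{-j}\zeta$, $j\ge1$, with weights $w_u=2^{-j-1}w$. Writing $u_i$ for $u_i(\hat z_i)$, the wealth of a bet is
$$K_0(u)=1,\qquad K_i(u)=K_{i-1}(u)\,\frac{1+u_ie_i+u_i^2e_i^2}{1+2u_i^2}.$$
The quadratic term, in the spirit of Catoni (2012), keeps wealth positive when outcomes are unbounded. Define
$$F_i^Y(z)=\sum_{u\text{ of type }Y}w_uK_{i-1}(u)\frac{u_i(z)}{1+2u_i(z)^2},$$
and $F_i^D$ likewise. These series converge uniformly in $z$. Let $\Pi$ be the projection onto $\mathcal Z$. We take $\hat z_i$ to be the lexicographically smallest solution of
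$$z=\Pi\big(z+(F_i^Y(z),F_i^D(z))\big),\tag{3}$$
which exists by Brouwer's theorem.

**Tests.** Write $z=(z_1,z_2)$. An *outcome anchor* is a set $A\subset[n]$, depending only on the covariates, with predictable values $v_i\in[0,1]$. A *treatment anchor* is the same with $v_i\in[\kappa,1]$. Each anchor carries two tests, which vanish off $A$ and on $A$ are as follows.

| | Type $Y$ | Type $D$ |
|---|---|---|
| Outcome anchor | $v_i-z_1$ | $\kappa(v_i-z_1)/z_2$ |
| Treatment anchor | $\kappa(1/z_2-1/v_i)$ | $v_i-z_2$ |

Each $\tilde f_j$ is used as an outcome anchor and each $\tilde g_j$ as a treatment anchor, with $A=[n]$. Their tests have weight $1/(8M)$ each.

For model $\mathcal M_k$, take an $L$ attaining the minimum in (1). Since $\delta_L=1$, we may take $\mathcal C(\epsilon_L,\delta_L)=\{(\emptyset,\mathbf 1)\}$ and $\mathcal C(\delta_L,\epsilon_L)=\{([n],\mathbf 1)\}$. The model contributes tests at levels $0,\dots,L$.

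- *Level 0.* Each $(A,v)\in\mathcal C(\epsilon_0,\delta_0)$ gives an outcome anchor on $A$ and a treatment anchor on its complement.

- *Level $l\ge1$, outcome chains.* For each sequence $(A^j,v^j)\in\mathcal C(\epsilon_j,\delta_j)$, $0\le j\le l$, put $S_j=A^0\cap\dots\cap A^j$. Include the type $D$ tests
$$1_{S_l}(i)\,\frac\kappa{z_2}\operatorname{cl}\Big(\frac{v_i^l-v_i^{l-1}}{3\epsilon_l}\Big),\qquad 1_{S_{l-1}\setminus S_l}(i)\operatorname{cl}\Big(\frac{v_i^l-z_2}{\delta_l}\Big).\tag{4}$$

- *Level $l\ge1$, treatment chains.* For each sequence $(A^j,v^j)\in\mathcal C(\delta_j,\epsilon_j)$, $0\le j\le l$, put $S_j=[n]\setminus(A^0\cup\dots\cup A^j)$. Include the type $Y$ tests
$$1_{S_l}(i)\operatorname{cl}\Big(\frac{\kappa^2(1/v_i^{l-1}-1/v_i^l)}{3\epsilon_l}\Big),\qquad 1_{S_{l-1}\setminus S_l}(i)\operatorname{cl}\Big(\frac{v_i^l-z_1}{\delta_l}\Big).\tag{5}$$

Model $k$ receives total weight $1/(2k(k+1))$, divided equally among its levels and then equally within each level.

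### 5.2 Theoretical Results

Let $a_i=f_i-\hat f_i$ and $b_i=g_i-\hat g_i$. Since $\mathbb E_i\psi_i=f_i+a_ib_i/\hat g_i$, we have $\hat\mu_t-\mu_t=Z_n+B_n$, where
$$Z_n=\frac1n\sum_i(f_i-\mu_t)+\frac1n\sum_i(\psi_i-\mathbb E_i\psi_i),\qquad B_n=\frac1n\sum_i\frac{a_ib_i}{\hat g_i}.\tag{6}$$
Define the best first-stage errors by
$$\rho_Y^2=\min_{j\le M}\mathbb E\Big[\frac1n\sum_i(\tilde f_{j,i}-f_i)^2\Big],\qquad \rho_D^2=\min_{j\le M}\mathbb E\Big[\frac1n\sum_i(\tilde g_{j,i}-g_i)^2\Big],$$
and, with $\inf\emptyset=\infty$, let
$$\beta_n(P)=\min\Big\{\inf_{k:\,P\in\mathbf P(\mathcal M_k)}\Big[\Gamma_n(\mathcal M_k)+\frac{\log(kn)}n\Big],\ \ \rho_Y\rho_D+\frac{\log(2M)}n\Big\}.$$

**Theorem 3 (Estimation of Average Treatment Effects).** Under Assumptions 1 and 2, for every $n\ge2$,
$$\mathbb EZ_n=0,\qquad \mathbb EZ_n^4\le Cn^{-2},\qquad \mathbb E|B_n|\le C\beta_n(P).$$

The first term in $\beta_n$ says that the estimator does as well as our bound for the simplest correct model on the list. The second needs no correct model. It gives the usual product of errors at the best first-stage choices, and so also covers approximate sparsity. As many as $e^{o(\sqrt n)}$ tuning values may be tried at no first-order cost.

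For inference, fix a contrast $\tau=\sum_t\gamma_t\mu_t$. Split the sample into $J$ blocks of size $m=\lfloor n/J\rfloor$, where $J\to\infty$ arbitrarily slowly and $J=o(n)$. Apply (2) within each block, at each level with $\gamma_t\ne0$, to obtain $\hat\tau^{(1)},\dots,\hat\tau^{(J)}$. Set
$$\hat\tau=\frac1J\sum_j\hat\tau^{(j)},\qquad \hat\Omega=\frac mJ\sum_j(\hat\tau^{(j)}-\hat\tau)^2.$$
Let $\sigma_t^2(x)$ be the variance of $Y$ given $D=t$ and $X=x$.

**Theorem 4 (Uniformly Valid Inference).** Let $\mathbf P_n$ be sets of laws obeying Assumptions 1 and 2, with $\sum_t\gamma_t^2\mathbb E[\sigma_t^2(X)]$ bounded away from zero. Suppose that $\sqrt n\sup_{P\in\mathbf P_n}\beta_m(P)\to0$ at each level with $\gamma_t\ne0$. Then $\hat\Omega$ is uniformly bounded in probability and, for $c_\alpha=\Phi^{-1}(1-\alpha/2)$,
$$\sup_{P\in\mathbf P_n}\Big|\mathbb P_P\Big[|\hat\tau-\tau|\le c_\alpha\sqrt{\hat\Omega/n}\Big]-(1-\alpha)\Big|\to0.$$

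Take $J=\lceil\log n\rceil$ and a list of polynomial length. By Lemma 1, the bias condition holds over the union of all listed models for which $\bar r_n\log^3n=o(n^{-1/2})$ uniformly. The forecasts need not converge to any limit.

### 5.3 Efficiency Considerations

Efficiency needs only consistency of some first stage, at any rate. Let $\psi^*_{t,i}$ be $\psi_i$ evaluated at the true $(f_i,g_i)$ for level $t$.

**Corollary 2.** In the setting of Theorem 4, take $P_n\in\mathbf P_n$. Suppose that $\log M=o(m)$ and that $\rho_Y+\rho_D\to0$ at block size $m$, at each relevant level. Then
$$\sqrt n(\hat\tau-\tau)=\frac1{\sqrt n}\sum_{i=1}^n\sum_t\gamma_t(\psi^*_{t,i}-\mu_t)+o_{P_n}(1).$$

This is the efficient influence function of the nonparametric model (Hahn, 1998).

## 6 Lower Bounds

The next result holds for each individual model.

**Theorem 5 (Necessity).** In each of the following cases, every estimator satisfies
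$$\sup_{P\in\mathbf P(\mathcal M)}\mathbb P_P\big[|\hat\mu-\mu_t|\ge\Delta\big]\ge1/4.$$

1. $n\ge2$, $\underline r_n\ge Cn^{-1/2}\log^3n$, and $\Delta=c\,\underline r_n/\log^3n$.
2. $n$ is arbitrary, $V(\epsilon,\epsilon)=\infty$, and $\Delta=c\epsilon^2$.

Applied to the midpoint of an interval, the theorem also bounds the length of any honest 90% confidence interval. The constructions use binary outcomes equal to zero whenever $D\ne t$. They therefore apply to contrasts such as $\mu_1-\mu_0$, even if the other potential outcomes are known.

The remaining gap between $\underline r_n$ and $\bar r_n$ cannot be removed using the dimension.

**Theorem 6 (Both Bounds Are Attained).**

1. For every model $\mathcal M$ and every $n$, there is a model $\mathcal M'$ whose mutual dimension is nowhere larger than that of $\mathcal M$, and for which $R_n(\mathcal M')\ge c\,\bar r_n(\mathcal M)$.
2. Let $\mathcal X=[k]$, $\mathcal F=[\frac12,\frac12+\epsilon]^k$ and $\mathcal G=[\frac12,\frac12+\delta]^k$, with $\epsilon,\delta\le\frac12$. Then $R_n\le C(n^{-1/2}+\underline r_n)$.

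For instance, take $k\asymp n^{3/4}$ and $\epsilon=\delta\asymp n^{-1/8}$ in part 2. This model has risk $O(n^{-1/2})$, while part 1 gives a model of no larger dimension with risk at least $cn^{-1/4}$. Thus no criterion monotone in $V$ can decide root-$n$ estimability for all models.

## 7 Discussion

Uniform estimability of a treatment effect depends on where the two models are flexible together. We gave an exact criterion for consistency, the minimax rate up to logarithms for models whose dimension is stable across scales, and the threshold exponent for doubly-robust inference.

Two questions remain open. First, for general nonparametric models the rate lies between $\underline r_n$ and $\bar r_n$, and locating it requires a further invariant. Higher-order estimators exploit such additional structure and can beat $\bar r_n$ in Hölder classes (Robins et al., 2008).

Second, our results are statistical. Combining $M$ first stages needs only $4M$ tests, but covers of general models may be exponentially large. We do not claim an efficient algorithm for them, and we report no numerical evidence.

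## Appendix A. Proofs for Treatment Effect Inference

### A.1 Lemmas

Expectations in this subsection are conditional on $x_1,\dots,x_n$. Write $\zeta_i=\zeta_i(\hat z_i)$ and $\bar e_i=\mathbb E_ie_i$. Then $\bar e_i=g_ia_i$ for type $Y$ and $\bar e_i=b_i$ for type $D$. In both cases $|\bar e_i|\le1$ and $\mathbb E_ie_i^2\le2$.

**Lemma A.1 (Calibration).** Let $\zeta$ be a test of weight $w$, and let $\lambda=1+\log(1/w)$. Then:

- (a) $\mathbb E|\sum_i\zeta_i\bar e_i|\le2\,\mathbb E\sum_i\zeta_i^2+C\lambda$.
- (b) $\mathbb E|\sum_i\zeta_i\bar e_i|\le C\sqrt{n(\lambda+\log n)}$.
- (c) If $\zeta_i\bar e_i\ge\kappa\zeta_i^2/2-\nu_i$ for all $i$, with $\nu_i\ge0$, then $\mathbb E\sum_i\zeta_i^2\le C(\mathbb E\sum_i\nu_i+\lambda)$.

*Proof.* The projection in (3) acts coordinatewise, and $(f_i,g_i)\in\mathcal Z$. Hence $F_i^Y(\hat z_i)a_i\le0$ and $F_i^D(\hat z_i)b_i\le0$. For each bet,
$$\mathbb E_iK_i(u)\le K_{i-1}(u)\Big(1+\frac{u_i\bar e_i}{1+2u_i^2}\Big).$$
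So the conditional expected increase in $\sum_uw_uK_i(u)$ is at most $F_i^Y(\hat z_i)g_ia_i+F_i^D(\hat z_i)b_i\le0$. It follows that $\mathbb EK_n(u)\le1/w_u$.

Next, $(1+s+s^2)^{-1}\le1-s+s^2$ for all real $s$. Therefore
$$\mathbb E_i\frac{K_{i-1}(u)}{K_i(u)}\le(1+2u_i^2)(1-u_i\bar e_i+2u_i^2)\le\exp(-u_i\bar e_i+4u_i^2).$$
With $G=\sum_i(u_i\bar e_i-4u_i^2)$, iteration gives $\mathbb E[e^G/K_n(u)]\le1$. By the Cauchy–Schwarz inequality, $\mathbb Ee^{G/2}\le w_u^{-1/2}$. Integrating the resulting tail bound gives $\mathbb EG_+\le\log(1/w_u)+2$. Thus, for $\eta=\pm2^{-j}$,
$$\mathbb E\Big(\eta\sum_i\zeta_i\bar e_i-4\eta^2\sum_i\zeta_i^2\Big)_+\le\lambda+j+2.\tag{A.1}$$

For (a), take $\eta=\pm1/2$. For (c), take $\eta\in(\kappa/32,\kappa/16]$. For (b), put $\lambda'=\lambda+\log n$. The claim is trivial if $\lambda'>n$. Otherwise use both signs with $\frac14\sqrt{\lambda'/n}<|\eta|\le\frac12\sqrt{\lambda'/n}$, so that $j\le C\log n$. ∎

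**Lemma A.2 (Anchors).** Let both tests of an anchor have weight at least $w$, and let $\lambda=1+\log(1/w)$. For an outcome anchor,
$$\mathbb E\sum_Aa_i^2+\mathbb E\Big|\sum_A(v_i-\hat f_i)\frac{b_i}{\hat g_i}\Big|\le C\Big(\mathbb E\sum_A(v_i-f_i)^2+\lambda\Big).$$
For a treatment anchor,
$$\mathbb E\sum_Ab_i^2+\mathbb E\Big|\sum_A\Big(\frac1{\hat g_i}-\frac1{v_i}\Big)g_ia_i\Big|\le C\Big(\mathbb E\sum_A(v_i-g_i)^2+\lambda\Big).$$

*Proof.* For an outcome anchor, the type $Y$ test is $\zeta_i=v_i-\hat f_i$ on $A$, and
$$\zeta_i\bar e_i=g_i\zeta_i(\zeta_i+f_i-v_i)\ge\kappa\zeta_i^2/2-(f_i-v_i)^2/2.$$
Lemma A.1(c) bounds $\mathbb E\sum_A\zeta_i^2$, and hence $\mathbb E\sum_Aa_i^2$. The type $D$ test is at most $|\zeta_i|$ in absolute value, so Lemma A.1(a) bounds the other term.

For a treatment anchor, apply Lemma A.1(c) in the same way to $\zeta_i=v_i-\hat g_i$. Then apply Lemma A.1(a) to the type $Y$ test, which is at most $|\zeta_i|/\kappa$ in absolute value. ∎

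### A.2 Proof of Theorem 3

The first sum in $Z_n$ has bounded, centered, i.i.d. terms. The second has martingale differences with bounded fourth moments. Burkholder's inequality gives the claims about $Z_n$. For $B_n$ we use the identity
$$\frac{a_ib_i}{\hat g_i}=\Big(\frac1{\hat g_i}-\frac1{g_i}\Big)g_ia_i.\tag{A.2}$$

*Step 1: the first-stage bound.* Let $\tilde f$ and $\tilde g$ attain $\rho_Y$ and $\rho_D$, and put $\lambda=1+\log(8M)$. Integrating Lemma A.2 over the covariates gives
$$\mathbb E\sum_ia_i^2\le C(n\rho_Y^2+\lambda),\qquad \mathbb E\sum_ib_i^2\le C(n\rho_D^2+\lambda).\tag{A.3}$$
Suppose $\rho_Y\le\rho_D$, and write $a_i=(\tilde f_i-\hat f_i)+(f_i-\tilde f_i)$. Lemma A.2 handles the first part, and the Cauchy–Schwarz inequality with (A.3) the second:
$$n\mathbb E|B_n|\le C(n\rho_Y^2+\lambda)+C\sqrt n\rho_Y\sqrt{n\rho_D^2+\lambda}\le C(n\rho_Y\rho_D+\lambda).$$
If $\rho_D<\rho_Y$, use (A.2), add and subtract $1/\tilde g_i$, and argue in the same way with the treatment anchor.

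*Step 2: selecting charts.* Let $P\in\mathbf P(\mathcal M_k)$ and condition on the covariates. Choose $(A^0,v^0)\in\mathcal C(\epsilon_0,\delta_0)$ fitting the true pair of functions. Extend it to an outcome chain and to a treatment chain, each consisting of fitting charts at levels $0,\dots,L$. These choices are nonrandom given the covariates. In both chains $S_L=\emptyset$.

Level $l$ has at most $4\exp(h_0+\dots+h_l)$ tests. So, for each of them, $1+\log(1/w)+\log n$ is at most
$$\lambda_l=h_0+\dots+h_l+C\log(kn).$$

*Step 3: units in $A^0$.* Use the outcome chain, and put $T_l=S_{l-1}\setminus S_l$. The sets $T_1,\dots,T_L$ partition $A^0$. For $i\in A^0$,
$$a_i=(v_i^0-\hat f_i)+\sum_{l=1}^L1_{S_l}(i)(v_i^l-v_i^{l-1})+\sum_{l=1}^L1_{T_l}(i)(f_i-v_i^{l-1}).$$
Multiply by $b_i/\hat g_i$ and sum over $A^0$. We bound the expected absolute value of each resulting term.

The first term contributes at most $C(n4^{-L}+\lambda_0)$, by Lemma A.2.

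On $S_l$ we have $|v_i^l-v_i^{l-1}|\le3\epsilon_l$, so clipping has no effect in the first test of (4). By Lemma A.1(b), the $l$th term of the first sum contributes at most $C\epsilon_l\sqrt{n\lambda_l}$.

On $T_l$ we have $|f_i-v_i^{l-1}|\le2\epsilon_l$ and $|g_i-v_i^l|\le\delta_l$. Let $\zeta$ be the second test of (4). Since $|s|\le s\operatorname{cl}(s/\delta_l)+\delta_l$ for all $s$, we get $|b_i|\le\zeta_ib_i+3\delta_l$ on $T_l$. Lemma A.1(b) and $\epsilon_l\delta_l=4^{-L}$ then show that the $l$th term of the second sum contributes at most
$$\frac{2\epsilon_l}\kappa\,\mathbb E\sum_{T_l}|b_i|\le C\epsilon_l\sqrt{n\lambda_l}+C4^{-L}|T_l|.$$

*Step 4: the remaining units.* Now use the treatment chain, with its own $v^l$, $S_l$ and $T_l$. For $i\notin A^0$,
$$\frac1{\hat g_i}-\frac1{g_i}=\Big(\frac1{\hat g_i}-\frac1{v_i^0}\Big)+\sum_{l=1}^L1_{S_l}(i)\Big(\frac1{v_i^{l-1}}-\frac1{v_i^l}\Big)+\sum_{l=1}^L1_{T_l}(i)\Big(\frac1{v_i^{l-1}}-\frac1{g_i}\Big).$$
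Multiply by $g_ia_i$, as in (A.2), and sum. The first term is handled by the treatment anchor. The increments on $S_l$ are at most $3\epsilon_l/\kappa^2$ in absolute value, so they are handled by the first test of (5).

On $T_l$, the last difference is at most $2\epsilon_l/\kappa^2$ in absolute value, and $|f_i-v_i^l|\le\delta_l$. The second test $\zeta$ of (5) therefore satisfies $g_i|a_i|\le\zeta_ig_ia_i+3\delta_l$ there. All three bounds of Step 3 follow.

*Step 5: summation.* We have shown that
$$n\mathbb E|B_n|\le C\Big(n4^{-L}+\lambda_0+\sum_{l=1}^L\epsilon_l\sqrt{n\lambda_l}\Big).$$
The square root is subadditive and $\sum_{l\ge j}\epsilon_l\le2\epsilon_j$. So the last sum is at most
$$2\sum_{j=0}^L\epsilon_j\sqrt{nh_j}+C\epsilon_0\sqrt{n\log(kn)}.$$
Finally, $\epsilon_0\sqrt{nh}\le n4^{-L}+h$ for every $h\ge0$. Hence $\mathbb E|B_n|\le C(\Gamma_n(\mathcal M_k)+\log(kn)/n)$. ∎

### A.3 Proofs of Theorem 4 and Corollary 2

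Constants here may depend on the contrast and the variance lower bound. It suffices to consider an arbitrary sequence $P_n\in\mathbf P_n$. By (6),
$$\sqrt m(\hat\tau^{(j)}-\tau)=U_j+E_j,$$
where $U_j$ collects the $Z$ terms and $E_j$ the $B$ terms. The $U_j$ are i.i.d. and centered, with $\mathbb EU_j^4\le C$. By Theorem 3,
$$\mathbb E\Big[J^{-1/2}\sum_j|E_j|\Big]\to0.\tag{A.4}$$

Let $\Omega_n=\mathbb EU_1^2$. The two sums defining $Z$ in (6) are uncorrelated. Conditioning each martingale difference additionally on $d_i$, and using $\hat g_i\le1$, gives
$$\Omega_n\ge\kappa\sum_t\gamma_t^2\mathbb E[\sigma_t^2(X)]\ge c.$$
Lyapunov's theorem, (A.4) and $mJ/n\to1$ give $\sqrt n(\hat\tau-\tau)/\sqrt{\Omega_n}\to_dN(0,1)$.

The sample variance of the $U_j$ equals $\Omega_n+o_{P_n}(1)$, by Chebyshev's inequality. Its square root differs from $\hat\Omega^{1/2}$ by at most $(J^{-1}\sum_jE_j^2)^{1/2}\le J^{-1/2}\sum_j|E_j|$. Thus $\hat\Omega/\Omega_n\to_{P_n}1$, which proves Theorem 4.

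For the corollary, note that at each level
$$\psi_i-\psi_{t,i}^*=-a_i\Big(1-\frac{d_i^t}{\hat g_i}\Big)+d_i^t(y_i-f_i)\Big(\frac1{\hat g_i}-\frac1{g_i}\Big).$$
Its conditional second moment is at most $C(a_i^2+b_i^2)$. Also, $U_j$ minus the normalized block sum of $\sum_t\gamma_t(\psi^*_{t,i}-\mu_t)$ is a normalized sum of these differences, each centered by $\mathbb E_i$. By (A.3) it has mean zero and variance $o(1)$. Blocks are independent, and the fewer than $J$ unused observations are negligible. ∎

## Appendix B. Proofs for Charts and the Mutual Dimension

### B.1 Lemmas

Fix $n\ge2$, scales $\epsilon,\delta\ge1/n$, and points $x_1,\dots,x_n$. Round function values up to multiples of $n^{-2}$. Let $F$ and $G$ be the finite sets of rounded vectors produced by $\mathcal F$ and $\mathcal G$.

A *cube* of $(F,G)$ is a set $S\subset[n]$ together with grid values
$$\phi_i^1\ge\phi_i^0+2\epsilon,\qquad \pi_i^1\ge\pi_i^0+2\delta\qquad(i\in S),$$
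such that the restriction of $F$ to $S$ contains $\prod_{i\in S}\{\phi_i^0,\phi_i^1\}$ and that of $G$ contains $\prod_{i\in S}\{\pi_i^0,\pi_i^1\}$. Its size is $|S|$. A pair of nonempty sets has exactly one cube of size zero. A pair with an empty member has no cubes.

The next proof adapts the halving argument of Alon, Hanneke, Holzman and Moran (2021) to two real-valued classes.

**Lemma B.1.** If $q$ is the largest size of a cube, there is a $(5\epsilon,5\delta)$-cover with at most $\exp(Cq\log^2n)$ charts.

*Proof.* For $F'\subset F$ and $G'\subset G$, let $W_i(F',G')$ count their cubes with $S\subset\{i,\dots,n\}$. Then
$$W_1(F,G)\le\big(1+n(n^2+1)^4\big)^q.$$
Fix $i$. Let $F'_\phi$ and $G'_\pi$ be the subsets whose $i$th coordinate equals $\phi$ and $\pi$, respectively. Call two pairs $(\phi,\pi)$ and $(\phi',\pi')$ *separated* if $|\phi-\phi'|\ge2\epsilon$ and $|\pi-\pi'|\ge2\delta$. For separated pairs,
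$$W_{i+1}(F'_\phi,G'_\pi)+W_{i+1}(F'_{\phi'},G'_{\pi'})\le W_i(F',G').\tag{B.1}$$
Indeed, every cube counted on the left is a cube of $(F',G')$. A cube counted twice yields a further one, obtained by adjoining $i$ with the values $\{\phi,\phi'\}$ and $\{\pi,\pi'\}$.

Call $(\phi,\pi)$ *heavy* if $W_{i+1}(F'_\phi,G'_\pi)>W_i(F',G')/2$. By (B.1), no two heavy pairs are separated. If there is a heavy pair, let $(\phi_0,\pi_0)$ be the lexicographically first. We claim that one of the following holds:

- (I) every heavy pair has $|\phi-\phi_0|<4\epsilon$;
- (II) every heavy pair has $|\pi-\pi_0|<4\delta$.

Suppose (I) fails at a heavy pair $(\phi_1,\pi_1)$. Then $|\pi_1-\pi_0|<2\delta$. Any heavy $(\phi,\pi)$ has $|\phi-\phi_j|\ge2\epsilon$ for some $j\in\{0,1\}$, and hence $|\pi-\pi_j|<2\delta$ for that $j$. This gives (II).

Now take $(f,g)\in\mathcal F\times\mathcal G$, with rounded vectors $(\bar f,\bar g)$. Start from $(F',G')=(F,G)$ and build a chart for $i=1,\dots,n$ as follows.

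- If $(\bar f_i,\bar g_i)$ is heavy, leave $(F',G')$ unchanged. If (I) holds, put $i\in A$ and $v_i=\phi_0$. Otherwise put $i\notin A$ and $v_i=\pi_0$.
- If it is not heavy, *record* $(i,\bar f_i,\bar g_i)$. Put $i\in A$ and $v_i=\bar f_i$, and replace $(F',G')$ by $(F'_{\bar f_i},G'_{\bar g_i})$.

The chart fits $(f,g)$ at scale $(5\epsilon,5\delta)$, because rounding errors are at most $n^{-2}$.

Along the construction, $W_i(F',G')$ never increases, and it is at least halved at each record. It stays at least one, because $\bar f\in F'$ and $\bar g\in G'$ throughout. So there are at most $\log_2W_1(F,G)\le Cq\log n$ records. The records determine the chart, and each takes at most $n(n^2+1)^2$ values. This gives the stated count. ∎

**Lemma B.2.** Suppose $m$ of the points are $11\epsilon$-shattered by $\mathcal F$ and $11\delta$-shattered by $\mathcal G$. Then every $(5\epsilon,5\delta)$-cover has at least $2^m$ charts, and there is a cube of size at least $cm/\log^2n$.

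*Proof.* Consider the $4^m$ shattering pairs $(f_S,g_{S'})$. If one chart fits two of them, their regressions differ by at most $10\epsilon$ on $A$, and their propensity scores by at most $10\delta$ off $A$. So the chart determines $S\cap A$ and $S'\setminus A$, and fits at most $2^m$ pairs. This proves the first claim. Lemma B.1 gives the second. ∎

### B.2 Proofs of Theorem 2 and Lemma 1

The lower bound in Theorem 2 is Lemma B.2, after repeating points to make up $n$. For the upper bound, the points of a cube are $\epsilon$-shattered by $\mathcal F$ at the levels $\phi_i^0$, and $\delta$-shattered by $\mathcal G$ at the levels $\pi_i^0$. Hence $q\le n\wedge V(\epsilon,\delta)$, and Lemma B.1 applies.

For Lemma 1, put $r=\bar r_n\vee n^{-1}$. Taking $L=1$ shows that $\Gamma_n\le1/4$, so we may assume $25r<1/4$. Take the largest $L$ with $4^{-L}>25r$.

The scales $\epsilon_l/5$ and $\delta_l/5$ are at least $1/n$, and their product exceeds $\bar r_n$. By the definition of $\bar r_n$, the mutual dimension at these scales, in either order, is less than $n\delta_l^2$. Theorem 2 gives $h_l\le Cn\delta_l^2\log^2n$. Therefore
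$$\Gamma_n\le C4^{-L}(\log^2n+L\log n)\le Cr\log^2n.$$

Next, multiplying both scales by $\sqrt{(n\wedge V(\epsilon,\delta))/n}$, when this is positive, produces a pair admissible for $\bar r_n$. So $\underline r_n\le\bar r_n$. An admissible pair has $n\wedge V\ge n\epsilon\delta$, so $\bar r_n^2\le\underline r_n$. Finally, multiplying a pair admissible for $\bar r_m$ by $\sqrt{m/n}$ makes it admissible for $\bar r_n$. ∎

## Appendix C. Proofs of the Lower Bounds and Theorem 1

### C.1 Proof of Theorem 5

At a point of a cube, let $Q_{jk}$ be the conditional law of $(d^t,y)$ with propensity score $\pi^k$, a Bernoulli outcome of mean $\phi^j$ under treatment, and $y=0$ otherwise. Set
$$\xi_{10}=\pi^1,\qquad \xi_{00}=-\pi^1,\qquad \xi_{11}=-\pi^0,\qquad \xi_{01}=\pi^0.$$
The difference $Q_{1k}-Q_{0k}$ is $\pi^k$ times a signed measure that does not depend on $k$. Hence
$$\sum_{j,k}\xi_{jk}=0,\qquad \sum_{j,k}\xi_{jk}Q_{jk}=0,\qquad \sum_{j,k}\xi_{jk}\phi^j=(\phi^1-\phi^0)(\pi^1-\pi^0).\tag{C.1}$$

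**Part 1.** Choose $\epsilon,\delta$ so that $m=n\wedge V(\epsilon,\delta)$ satisfies $\epsilon\delta m/n\ge\underline r_n/2$. If the constant in the hypothesis is large, then $n$ is large, $\epsilon\wedge\delta\ge11/n$, and $m\ge\sqrt n$.

Apply Lemma B.2 at scales $(\epsilon/11,\delta/11)$ and discard points if necessary. This gives a cube on points labeled $0,\dots,q$, with $q\asymp m/\log^2n$ and gaps at least $2\epsilon/11$ and $2\delta/11$.

*The priors.* Let $K=\lceil2\log_2n\rceil$. For $s\in[K]$, define
$$\omega_s=\frac{s^2}{12K},\qquad \ell_s=\prod_{r\in[K]\setminus\{s\}}\frac{r^2}{r^2-s^2},\qquad Z=\sum_{r=1}^Kr^{-2}\in[1,2).$$
The $\ell_s$ are the Lagrange weights for extrapolating from the nodes $\omega_s$ to zero. Direct calculation gives $|\ell_s|=2K!^2/((K-s)!(K+s)!)\le2$. Exactness on polynomials of degree below $K$ gives
$$\sum_ss^{-2}\ell_s\omega_s^r=\frac{1\{r=1\}}{12K},\qquad 1\le r\le K.\tag{C.2}$$

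Under the prior with sign $\pm$, draw $(s,j,k)$ independently at each of the points $1,\dots,q$, with probabilities
$$\frac{s^{-2}}{4Z}\Big(1\pm\frac{\ell_s\xi_{jk}}2\Big).$$
These are nonnegative and, by (C.1), sum to one. The marginal law of $s$ does not depend on the sign. Give the point intensity $\omega_s$ and conditional law $Q_{jk}$. Give point $0$ intensity $2n$ and conditional law $Q_{00}$.

Let $\tilde P$ be the resulting law, with covariate probabilities proportional to the intensities. By the definition of a cube, there is a $P\in\mathbf P(\mathcal M)$ with the same covariate law whose two functions are within $n^{-2}$ of those of $\tilde P$. Thus $\mathrm{TV}(P^n,\tilde P^n)\le2/n$ and $|\mu_t(P)-\mu_t(\tilde P)|\le n^{-2}$.

*The mixtures are close.* First let each point receive an independent Poisson number of observations, with mean equal to its intensity. At one of the points $1,\dots,q$, on the event that the count is $r$, the two mixtures differ by
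$$\frac1{4Z}\Big(\sum_ss^{-2}\ell_s\frac{e^{-\omega_s}\omega_s^r}{r!}\Big)\sum_{j,k}\xi_{jk}Q_{jk}^{\otimes r}.$$
For $r\le1$ this vanishes by (C.1). For $r\ge2$, expand the exponential. By (C.2), all terms of total degree at most $K$ vanish. Since $\omega_s\le K/12$, the total variation distance at this point is at most
$$\sum_{r+a>K}\frac{(K/12)^{r+a}}{r!\,a!}=\sum_{b>K}\frac{(K/6)^b}{b!}\le\sum_{b>K}(e/6)^b\le2^{-K}\le n^{-2}.$$
Over all points it is at most $1/n$.

The total count is at least $n$ with probability at least $1-2/n$. On that event, $n$ observations selected in random order have law $\tilde P^n$. So the two mixtures of $P^n$ are within $9/n$ in total variation.

*The targets are far apart.* Write $\mu_t(\tilde P)=U/W$. Here $W\ge2n$ is the total intensity, and $U$ is the intensity-weighted sum of regression values. Put $\theta_\pm=\mathbb E_\pm U/\mathbb EW$. At each point $\mathbb E\omega_s\le1$ and $\mathbb E\omega_s^2\le K$, so $\mathbb EW\le3n$. By (C.1) and (C.2),
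$$\theta_+-\theta_-\ge\frac{c\,q\,\epsilon\delta}{nK}\ge\frac{c\,\underline r_n}{\log^3n}.$$
Under either prior, $U-\theta_\pm W$ has mean zero and variance at most $qK\le Cn$. So $|\mu_t(P)-\theta_\pm|\le Cn^{-1/2}$ with prior probability at least $7/8$. This deviation is at most $(\theta_+-\theta_-)/4$ when the constant in the hypothesis is large enough.

Suppose an estimator had error below $(\theta_+-\theta_-)/4$ with probability above $3/4$ for every $P$. Comparing it with $(\theta_++\theta_-)/2$ would test between the mixtures with total error at most $3/4$. But the total error is at least $1-9/n$, a contradiction.

**Part 2.** Fix $n$. Apply Lemma B.2 with a large integer $N$ in place of $n$. As $N\to\infty$, we obtain cubes of size $q\to\infty$, with gaps at least $2\epsilon/11$ and rounding error $N^{-2}\to0$.

Let $X$ be uniform on the points of the cube. Draw $(j,k)$ independently at each point with probabilities $(1\pm\xi_{jk})/4$. By (C.1), the two mixtures agree unless two observations share a point, which has probability at most $n^2/q$.

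The prior means of $\mu_t$ differ by at least $2\epsilon^2/121$, and the prior variances are at most $1/q$. Replace rounded laws by laws in the model as before. For large $N$, the same testing argument applies. ∎

### C.2 Proof of Theorem 6

**Part 1.** We may assume $\bar r_n>0$. Choose a pair admissible for $\bar r_n$ with $\epsilon\delta\ge\bar r_n/2$. Put $k=\lceil n(\epsilon\vee\delta)^2\rceil\le V(\epsilon,\delta)$, $a=\epsilon/8$ and $b=\delta/8$. On $\{-1,1\}^k$, let $\chi_S(x)=\prod_{j\in S}x_j$ for nonempty $S\subset[k]$, and define
$$\mathcal F'=\{\tfrac12+a\chi_S\}_S\cup\{\tfrac12+2ab\},\qquad \mathcal G'=\{\tfrac12+b\chi_S\}_S\cup\{\tfrac12\}.$$
Each class has $2^k$ members, so their mutual dimension is at most $k$. It is zero unless the two scales are at most $\epsilon$ and $\delta$. Hence it is nowhere larger than $V$.

Take $X$ uniform and outcomes binary. Let $P_0$ use the two constants, and let $P_S$ use the two functions indexed by $S$. The targets differ by $2ab$. The likelihood ratio is $1+\chi_S(x)\varrho(d^t,y)$, where $\mathbb E_0\varrho=0$ and
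$$\mathbb E_0\varrho^2=2b^2+\frac{(a+b)^2}{1+4ab}+\frac{(a-b)^2}{1-4ab}\le\frac{(\epsilon\vee\delta)^2}9.$$
The $\chi_S$ are orthonormal. So the chi-square divergence of the uniform mixture of the $P_S^n$ from $P_0^n$ is
$$\frac{(1+\mathbb E_0\varrho^2)^n-1}{2^k-1}\le\frac{e^{k/9}-1}{2^k-1}\le1.$$
The total variation distance is at most $1/2$, and therefore $R_n(\mathcal M')\ge c\epsilon\delta$.

Taking $\epsilon=\delta=\sqrt{k/n}$ with $k\le n$, and using the $M=2^k$ members of each class as first stages, gives $\rho_Y=\rho_D=0$ and risk at least $c\log(M)/n$. So that term in Theorem 3 is also unimprovable.

**Part 2.** Here $\underline r_n=\epsilon\delta(n\wedge k)/n$. Consider a cell with regression $f$, propensity score $g$, and $N\ge1$ observations. Let $N_1$ of them be treated, with mean outcome $\bar y$. Estimate $f$ by
$$\frac12+\frac{1\{N_1>0\}(\bar y-\frac12)}{1-2^{-N}}.$$
Given the covariates, this has variance at most $C/N$. Its bias is nonnegative and equals
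$$\Big(f-\frac12\Big)\frac{2^{-N}-(1-g)^N}{1-2^{-N}}\le4\epsilon\delta N2^{-N}.$$
Average these estimates with weights $N/n$. The conditional variance is at most $C/n$. Each of the at most $n\wedge k$ occupied cells contributes bias at most $C\epsilon\delta/n$. Finally, $\mathbb E|n^{-1}\sum_if_i-\mu_t|\le n^{-1/2}$. ∎

### C.3 Proof of Theorem 1

In part 2, the upper bound follows from Theorem 3 with $\mathcal M_1=\mathcal M$ and from Lemma 1. The lower bound follows from Theorem 5(1), and is trivial for suitable constants when the hypothesis of that result fails.

In part 1, necessity is Theorem 5(2). For sufficiency, fix $L$. If the mutual dimension is finite at all scales, Theorem 2 gives $h_l=O(\log^2n)$ for every $l\le L$. Thus $\limsup_n\Gamma_n\le4^{-L}$. Since $L$ is arbitrary, $\Gamma_n\to0$, and Theorem 3 gives $R_n\to0$. ∎
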